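\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title[Maxwell equations on domains: the sharp range]{The sharp range of Strichartz estimates for Maxwell equations on three-dimensional domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Maxwell equations, wave equations on domains, Strichartz estimates, gliding rays}

\begin{document}

\begin{abstract}
We determine the exponents for which Strichartz estimates with an arbitrarily small derivative loss hold for isotropic Maxwell equations on all smooth three-dimensional domains with perfectly conducting boundary. They are given by $\frac1p+\frac1q\le\frac12$ and $\frac9p+\frac7q\le4$. The same estimates hold for the Dirichlet and the Neumann wave equation, where the range is new even for strictly convex domains. The proof reduces an arbitrary boundary to the Friedlander model by induction on scales and controls the caustics by incidence bounds. A new family of solutions in a cylinder shows that the range is optimal.
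\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subseteq\R^3$ be a smooth domain with compact boundary and outer normal $\mathbf n$. We study the dispersion of electric and magnetic fields $\cE,\cH:\R\times\Omega\to\R^3$ enclosed by a perfect conductor:
\begin{equation}\label{eq:Maxwell}
\left\{\begin{array}{lll}
\partial_t(\varepsilon\cE)=\nabla\times\cH-\mathcal J_e,&\ \nabla\cdot(\varepsilon\cE)=\rho_e,&\ (\cE\times\mathbf n)|_{\partial\Omega}=0,\\
\partial_t(\mu\cH)=-\nabla\times\cE,&\ \nabla\cdot(\mu\cH)=0,&\ (\cH\cdot\mathbf n)|_{\partial\Omega}=0.
\end{array}\right.
\end{equation}
The coefficients $\varepsilon,\mu\in C^\infty(\overline\Omega)$ are scalar, uniformly positive, and bounded with all derivatives. For $0\le s<\frac32$, $s\ne\frac12$, let $\mathbb H^s$ be the space of $(\cE,\cH)\in H^s(\Omega)^6$, subject to $(\cE\times\mathbf n)|_{\partial\Omega}=0$ if $s>\frac12$. We ask for which $p,q$ the estimate
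\begin{equation}\label{eq:Strichartz}
\|(\cE,\cH)\|_{L^p_TL^q}\lesssim\|(\cE,\cH)(0)\|_{\mathbb H^{\gamma+\delta}}+\|(\mathcal J_e,0)\|_{L^1_T\mathbb H^{\gamma+\delta}}+\|\rho_e\|_{L^p_TW^{-1,q}}
\end{equation}
holds for $T<\infty$ and all small $\delta>0$. Here $\gamma=3(\frac12-\frac1q)-\frac1p$.

Burq--Schippa \cite[Theorem~1.1]{BS} proved such estimates for $\frac3p+\frac2q\le1$. They measure $\rho_e(0)$ and $\nabla\cdot\mathcal J_e$ in $H^{\gamma-1+1/p+\delta}$. This space embeds into $W^{-1,q}$, so \eqref{eq:Strichartz} implies their form of the estimate.

\medskip

Their range comes from the scalar wave equation, for which we recall the known results in three dimensions. Without boundary, the admissibility condition is $\frac1p+\frac1q\le\frac12$. It persists outside a strictly convex obstacle by Smith--Sogge \cite{SS95}. For general boundaries, Burq--Lebeau--Planchon \cite{BLP} derived estimates from the spectral cluster bounds of \cite{SS07}. Blair--Smith--Sogge \cite{BSS} reached $\frac3p+\frac2q\le1$, which to our knowledge has not been improved.

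Inside strictly convex domains, the analysis of caustics begun by Ivanovici--Lebeau--Planchon \cite{ILP14} gives $\frac{12}p+\frac{10}q<5$. This is due to Ivanovici--Lascar--Lebeau--Planchon \cite{ILLP} for Dirichlet conditions and to Ivanovici--S\'anchez Sanz \cite{IS} for Neumann conditions. Conversely, Ivanovici \cite{I10,I12} showed that $\frac{24}p+\frac{20}q\le11$ is necessary for $q>4$. The examples in \cite{ILPa} improve her condition in two dimensions, but reproduce it in three.

We close the gap for general domains.

\begin{theorem}\label{thm:Main}
Let $2\le p\le\infty$ and $2\le q<\infty$. Then \eqref{eq:Strichartz} holds for solutions to \eqref{eq:Maxwell} if
\begin{equation}\label{eq:Range}
\frac1p+\frac1q\le\frac12\qquad\text{and}\qquad\frac9p+\frac7q\le4 .
\end{equation}
If $\rho_e=0$ and $p<\infty$, then $q=\infty$ is allowed as well.
\end{theorem}

\begin{theorem}\label{thm:Sharp}
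There is a smooth bounded convex domain on which \eqref{eq:Strichartz}, with $\varepsilon=\mu=1$, $\mathcal J_e=0$, and $\rho_e=0$, fails for small $\delta$ whenever \eqref{eq:Range} fails.
\end{theorem}

\begin{theorem}\label{thm:Wave}
On a smooth compact Riemannian three-manifold with boundary, let $\Delta$ be the Dirichlet or the Neumann Laplacian. If $2\le p,q\le\infty$ satisfy \eqref{eq:Range} and $\delta>0$, then
$\|e^{it\sqrt{-\Delta}}f\|_{L^p_TL^q}\lesssim\|(1-\Delta)^{(\gamma+\delta)/2}f\|_{L^2}$.
\end{theorem}

Thus all Euclidean exponents with $q\le4$, including $p=q=4$, are admissible on every smooth domain. For $q=\infty$ the threshold is $p=\frac94$. The earlier thresholds were $3$ for general domains and $\frac{12}5$ for strictly convex ones, and the earlier counterexamples gave $p\ge\frac{24}{11}$.

Like \cite{BS}, we need $\delta>0$. The scalar results of \cite{BSS,ILLP,IS} hold with $\delta=0$ in their smaller ranges, and we do not prove this in the new range. Theorem \ref{thm:Sharp} does not exclude a larger range on particular domains.

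\medskip

Several ingredients come from earlier work. We reflect across the boundary and decompose in the normal frequency as in \cite{SS07,BSS}, and we pass from local smoothing to Strichartz estimates as in \cite{ST}. The phases in Section \ref{section:Model} are polynomial versions of those of Melrose--Taylor \cite{MT}, in a scaling known in relativity as the Penrose limit. Poisson summation over gallery modes, the hierarchy of caustics, and the idea of averaging them in time are due to \cite{ILP14,ILLP,ILPb}. In \cite{ILPb} a loss of $\frac19$ in the decay rate was obtained for the two-dimensional model, and our threshold corresponds to the same loss. The counting in Section \ref{section:Conclusion} adapts the K\H ov\'ari--S\'os--Tur\'an argument and Marstrand's three-circle lemma (cf.\ \cite{Wolff}).

The new points are the reduction of a general boundary to tubes of almost constant curvature, the $L^4$ bound at caustics, the incidence bound, and the counterexample.

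\medskip

\emph{Outline of the paper.} Section \ref{section:Reduction} reduces Theorems \ref{thm:Main} and \ref{thm:Wave} to one scalar estimate, and Section \ref{section:Prelim} contains three lemmas. In Section \ref{section:Tubes} we decompose into tubes and carry out the induction on scales. In Section \ref{section:Model} we conjugate to the Friedlander model. The resulting gliding waves are estimated in Sections \ref{section:Kernel} and \ref{section:Conclusion}. Theorem \ref{thm:Sharp} is proved in Section \ref{section:Sharp}.

\section{Reduction to a scalar estimate}\label{section:Reduction}

Write $(x_*,x_3)\in\R^2\times\R$, with dual variables $(\xi_*,\xi_3)$. Let $(g^{ij})_{i,j\le2}$ be smooth on $\R^3$, uniformly positive, and bounded with all derivatives. For $\lambda\gg1$ we consider functions $u=\int e^{-i\lambda\tau t}u_\tau\,d\tau$, with $\tau$ in a fixed compact subset of $(0,\infty)$. Semiclassical operators act on $u_\tau$ with $h=(\lambda\tau)^{-1}$. Let
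\[
P^+=(hD_3)^2+\sum_{i,j\le2}hD_i\,g^{ij}(x_*,x_3)\,hD_j-1,
\]
and let $P$ be the same operator with coefficients $g^{ij}(x_*,|x_3|)$. With $\|\cdot\|$ the space-time $L^2$ norm and $\lambda^{-1}\lesssim\ell\lesssim1$, put
\[
\|u\|_\ell=\ell^{-1/2}\|u\|+\lambda\ell^{1/2}\|Pu\|,\qquad
\|u\|_S=\lambda^{-1/2}\|u\|_{L^4L^4}+\lambda^{-19/18}\|u\|_{L^{9/4}L^\infty}.
\]
The norms in $\|u\|_S$ are taken over $[0,1]\times\{x_3>0\}$. Define $\|u\|_\ell^+$ like $\|u\|_\ell$, with $P^+$ in place of $P$.

\begin{lemma}\label{lem:Free}
If $p>2$ and $\frac1p+\frac1q\le\frac12$, then $\|u\|_{L^p(\R;L^q(\R^3))}\lesssim\lambda^\gamma\|u\|^+_\ell$.
\end{lemma}

\begin{proof}
For smooth metrics without boundary, frequencies $\sim\lambda$, and $t_0\in I$ with $|I|\lesssim1$, the Strichartz estimate \cite{MSS,Tataru} reads
\[
\|u\|_{L^p_IL^q}\lesssim\lambda^{\gamma-1}\big(\|\nabla_{t,x}u(t_0)\|_{L^2}+\|\Box u\|_{L^1_IL^2}\big).
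\]
Apply it on intervals of length $\ell$, average in $t_0$, and sum in $\ell^2$. At spatial frequencies not comparable to $\lambda$, $P^+$ is elliptic. That part of $u$ is $O(\lambda^{-1/2}\|u\|_\ell^+)$ in $L^2H^2_h$, and Bernstein's inequality suffices.
\end{proof}

\begin{proposition}\label{prop:Scalar}
If $u\in L^2H^2$ is even or odd in $x_3$, then $\|u\|_S\lesssim_\delta\lambda^\delta\|u\|_1$ for every $\delta>0$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:Main} and \ref{thm:Wave}, given Proposition \ref{prop:Scalar}]
The operator $\mathcal M(\cE,\cH)=i(\varepsilon^{-1}\nabla\times\cH,-\mu^{-1}\nabla\times\cE)$ with domain $H_0(\mathrm{curl})\times H(\mathrm{curl})$ is self-adjoint in $L^2$ with weights $\varepsilon,\mu$. Let $\Pi$ be the projection onto its kernel. Fields in the range of $1-\Pi$ satisfy $\nabla\cdot(\varepsilon\cE)=\nabla\cdot(\mu\cH)=0$ and $\cH\cdot\mathbf n=0$. For them the div-curl estimates (\cite[Ch.~IX]{DL}, localized as in \cite[Appendix~C]{BS}) give $\|U\|_{H^{k+1}}\lesssim\|\mathcal MU\|_{H^k}+\|U\|_{L^2}$.

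Let $U=e^{-it\mathcal M}U_0$, where $\|U_0\|_{L^2}=1$ and $U_0$ has spectrum in $[\lambda,2\lambda]$. Negative spectrum is treated by conjugation. Then $\|U(t)\|_{H^k}\lesssim\lambda^k$, and $(\varepsilon\mu\partial_t^2-\Delta)U$ is of first order in $U$.

Take boundary normal coordinates for the metric $\varepsilon\mu\,dx^2$, and regard $\cE,\cH$ as one-forms. At $x_3=0$ we have $\cE_1=\cE_2=\cH_3=0$. Since $\mathbf n\times(\nabla\times\cH)=0$ there, also $\partial_3\cH_1=\partial_3\cH_2=0$. The divergence condition gives $\partial_3(c\,\cE_3)=0$ at $x_3=0$, with a smooth function $c>0$. Multiply these six components by a cutoff that is independent of $x_3$ near the boundary, and by a Schwartz function of $t$ with compact spectrum. Their odd or even extensions satisfy $\|u\|_1\lesssim1$.

Proposition \ref{prop:Scalar}, and in the interior the proof of Lemma \ref{lem:Free}, now give $\|U\|_{L^p_TL^q}\lesssim\lambda^{\gamma+\delta/2}$ for $(\frac1p,\frac1q)=(\frac14,\frac14)$ and $(\frac49,0)$. For $(0,\frac12)$ and $(0,0)$ this follows from the $H^k$ bounds. These four points span \eqref{eq:Range}, so H\"older's inequality gives the whole range. The same argument applies to $e^{it\sqrt{-\Delta}}$, and dyadic summation proves Theorem \ref{thm:Wave}.

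The spectral projection of $\mathcal M$ onto $\pm[\lambda,2\lambda]$ maps $\mathbb H^s$ to $L^2$ with norm $O(\lambda^{-s})$. For $s\le1$ this follows by interpolation between $s=0$ and $s=1$. For $1<s<\frac32$, use $\mathcal M:\mathbb H^s\to\mathbb H^{s-1}$. Low frequencies are covered by Sobolev embedding. Dyadic summation and Duhamel's formula therefore estimate $(1-\Pi)(\cE,\cH)$.

Finally, $(\cE^0,\cH^0)=\Pi(\cE,\cH)(t)$ is curl-free and satisfies the divergence and boundary conditions in \eqref{eq:Maxwell}. Let $\psi\in H^1_0$ solve $\nabla\cdot(\varepsilon\nabla\psi)-\psi=\rho_e(t)$. Elliptic regularity gives $\|\nabla\psi\|_{L^q}\lesssim\|\rho_e(t)\|_{W^{-1,q}}$. By the div-curl estimates, $(\cE^0-\nabla\psi,\cH^0)$ is bounded in $H^2$ by $\|(\cE,\cH)(t)\|_{L^2}$. This proves \eqref{eq:Strichartz}.
\end{proof}

\section{Preliminaries}\label{section:Prelim}

Fix a small $\epsilon>0$ and put
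\[
m=\lceil2/\epsilon\rceil,\qquad\varrho=\lambda^{-\epsilon/(m+1)} .
\]
Implicit constants may depend on $\epsilon$. We write $A\lessapprox B$ for $A\lesssim\lambda^{C\epsilon}B$ with an absolute constant $C$. Terms of size $O(\lambda^{-\infty})$ are called \emph{negligible} and are dropped. The cutoff $\chi\in C_c^\infty((-2,2))$ is even and equals $1$ on $[-1,1]$, and $\tilde\chi=\chi-\chi(2\,\cdot)$.

Stationary phase with large parameter $\Lambda$ is only applied to amplitudes that vary on scales $\gtrsim\lambda^\epsilon\Lambda^{-1/2}$. The full expansion is then valid, with negligible remainder. We refer to \cite{Stein,Zworski} for this, for van der Corput's lemma, and for the symbol calculus.

\begin{lemma}\label{lem:L2}
Let $S(z,\zeta)$ have bounded derivatives on a bounded subset of $\R^d\times\R^d$. Suppose that $\zeta\mapsto\partial_zS$ and $z\mapsto\partial_\zeta S$ are uniformly bi-Lipschitz. Let $b$ be compactly supported there, with values in a Hilbert space, and suppose $\|\partial_z^j\partial_\zeta^kb\|\lesssim\delta_1^{-|j|}\delta_2^{-|k|}$, where $\delta_1,\delta_2\le1$ and $\delta_1\delta_2\ge\hbar$. Then $f\mapsto\hbar^{-d/2}\int e^{iS/\hbar}\langle f(\zeta),b(z,\zeta)\rangle\,d\zeta$ is bounded on $L^2$.
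\end{lemma}

\begin{proof}
We may take $\delta_1\delta_2=\hbar$. Partition $z$ and $\zeta$ into cubes of sides $\delta_1$ and $\delta_2$. Each block has Hilbert--Schmidt norm $O(1)$. Integration by parts in $z$ or $\zeta$ gives rapid decay of the products $T_i^*T_j$ and $T_iT_j^*$ of blocks in the distance of the indices. The Cotlar--Stein lemma applies.
\end{proof}

\begin{lemma}\label{lem:Flux}
Let $\psi$ and $\beta$ be smooth and real, and $w=\beta(\psi)u$. Then
$|\operatorname{Re}\langle\langle d\psi,hD\rangle_gw,w\rangle|\lesssim\|\beta\|^2_{L^2(\R)}\|u\|_\ell^2$,
where $\langle\cdot,\cdot\rangle_g$ is the cometric of $P$.
\end{lemma}

\begin{proof}
The left side equals $|\operatorname{Im}\langle h^{-1}Pu,B(\psi)u\rangle|$, where $B(s)=\int_0^s\beta^2$.
\end{proof}

\begin{lemma}\label{lem:Curve}
Let $\Sigma\subseteq\R_t\times\R^d$ and $f_1,\dots,f_k:\Sigma\to\R$ be semialgebraic of bounded complexity, with $|f_i|\le\delta_i$. Suppose that the projection of $\Sigma$ to $\R_t$ has measure $\mathsf m\in(0,\infty)$. Then there is a $C^1$ arc in $\Sigma$, parametrized by $t$, and a point on it at which $|\frac d{dt}f_i|\lesssim\delta_i/\mathsf m$ for all $i$.
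\end{lemma}

\begin{proof}
Choose a semialgebraic section of the projection. After removing boundedly many points, it is $C^1$ and every $f_i$ is monotone along each remaining interval \cite[Chs.~3, 6, 7]{vdD}. Hence $\int|\frac d{dt}f_i|\,dt\lesssim\delta_i$, and Chebyshev's inequality concludes.
\end{proof}

\section{Decomposition into tubes}\label{section:Tubes}

\subsection{Tubes along boundary geodesics}
Let $\lambda^{-1+5\epsilon}\le\ell\le\lambda^{-\epsilon}$, and let $B$ be a ball of radius $\ell$ in the surface $\{x_3=0\}$. We parametrize the oriented geodesics $\Gamma$ of this surface near $B$ by two numbers: the signed distance to the centre of $B$ divided by $\ell$, and the direction at the closest point $\Gamma(0)$. With $s$ the arc length, put
\[
k(x_*,\xi_*)=\sum\partial_3g^{ij}(x_*,0)\xi_i\xi_j,\quad k_\Gamma(s)=k(\Gamma(s),\dot\Gamma(s)^\flat),\quad\kappa(\Gamma)=\sup_{|s|\le5\ell}|k_\Gamma(s)| .
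\]
Both $k_\Gamma(s)$ and $\kappa(\Gamma)$ are uniformly Lipschitz in the parameters.

Let $\omega_0\sim\lambda^{2\epsilon}(\lambda\ell)^{-1/2}$ be dyadic and $\omega_0\le\omega\lesssim\ell$. A \emph{family of $\omega$-tubes} consists of pairs $\nu=(\Gamma_\nu,\omega_\nu)$ with $\omega_\nu\sim\omega$ and $\omega$-separated parameters. Within one tube we write $\Gamma,\omega$ for $\Gamma_\nu,\omega_\nu$. With Fermi coordinates $(s_\Gamma,y_\Gamma)$ along $\Gamma$, the \emph{tube coordinates} $z=(x,s,y)$ and $v$ are
\begin{equation}\label{eq:TubeCoordinates}
x_3=\omega\ell x,\qquad s_\Gamma=\ell s,\qquad y_\Gamma=\omega\ell y,\qquad t=\ell(s-\omega^2v).
\end{equation}
Put $\hbar=(\lambda\omega^2\ell)^{-1}\lesssim\lambda^{-4\epsilon}$ and $e^{-i\lambda\tau t}u_\tau=e^{i\tau v/\hbar}U_\tau(z)$. Let $\zeta=(\xi,\sigma,\eta)$ be the frequency of $U_\tau$ for the semiclassical parameter $\hbar/\tau$.

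We say that $u$ is \emph{carried by} $\nu$ if it is supported in $|z|\lesssim1$ and, up to a negligible term, has frequencies $|\eta|\lesssim1$, $|\omega^2\sigma|\le\frac12$. Two tubes whose parameters differ by $\gg\omega$ are disjoint or cross at an angle $\gg\omega$. By non-stationary phase, functions $u_\nu$ carried by a family therefore satisfy
\begin{equation}\label{eq:Orthogonality}
\Big\|\sum u_\nu\Big\|^2\lesssim\sum\|u_\nu\|^2 .
\end{equation}
The same holds for the norms $\|\cdot\|_{\ell'}$ and $\|\cdot\|^+_{\ell'}$, since $Pu_\nu$ and $P^+u_\nu$ are also carried by $\nu$.

\begin{lemma}\label{lem:Tubes}
Let $u$ be even or odd, supported in $\{x_*\in B\}$, and $\|u\|_\ell\le1$. For each dyadic $\omega>\omega_0$ there are a family of $\omega$-tubes with $\ell\kappa(\Gamma_\nu)\sim\omega$ and functions $u_\nu$ carried by them such that
\[
\sum_\nu\|u_\nu\|_\ell^2\lesssim1,\qquad\Big\|u-\sum_\omega\sum_\nu u_\nu\Big\|_S\lessapprox1 .
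\]
The $u_\nu$ have the parity of $u$ and normal frequencies $|\xi|\lesssim1$.
\end{lemma}

\begin{proof}
\emph{Step 1: cutoffs.} Let $q$ be a function of the geodesic parameters that is smooth at scale $\omega\in[\omega_0,1]$ and supported in $\{\ell\kappa\lesssim\omega\}$. Regard it as a function of $(x_*,\xi_*)$. Multiply it by cutoffs to $x_*\in2B$ and to $||\xi_*|_g-1|\le\frac1{10}$, which equal one on $B$ and near $|\xi_*|_g=1$. Let $Q$ be the left quantization. The symbol satisfies
\[
|\partial_{x_*}^j\partial_{\xi_*}^kq|\lesssim(\omega\ell)^{-|j|}\omega^{-|k|},
\]
and its derivative along the geodesic flow is $\ell^{-1}$ times such a symbol.

Write $P=(hD_3)^2+P_\partial+V(|x_3|)$ with $V(0)=0$. The principal symbol of $V'(0)$ is $k$, which is $O(\omega/\ell)$ on the support of $q$. Since $h\le\omega^2\ell$, the calculus gives
\begin{equation}\label{eq:Commutators}
\|[P_\partial,Q]\|\lesssim\frac h\ell,\qquad\|[V(x_3),Q]\|\lesssim\frac{h|x_3|}{\omega\ell},\qquad\|V'(x_3)Q\|\lesssim\frac\omega\ell+|x_3| .
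\end{equation}
Let $G_\omega=\chi(x_3/(\omega\ell))\chi(hD_3/\omega)$. The second factor is a convolution at scale $h/\omega$. So the last bound in \eqref{eq:Commutators} yields $\|[V(|x_3|),G_\omega]Q\|\lesssim h/\ell$. Also $\|[(hD_3)^2,G_\omega]\|\lesssim h/\ell$. Hence $\|[P,G_\omega Q]\|\lesssim h/\ell$, and $\|G_\omega Qu\|_\ell\lesssim1$. This remains true for other compactly supported cutoffs in $G_\omega$ and for $\ell^2$-valued $q$.

\emph{Step 2: decomposition.} Choose $Q_\omega$ as above, with $q=1$ on $\{\ell\kappa\le\omega\}$ and $q=0$ on $\{\ell\kappa\ge2\omega\}$. For a small dyadic constant $\omega_1$ we have, summing over $\omega_0<\omega\le\omega_1$,
\begin{equation}\label{eq:Telescope}
\begin{split}
u={}&(1-G_{\omega_1}Q_{\omega_1})u+G_{\omega_0}Q_{\omega_0}u\\
&+\sum(G_\omega-G_{\omega/2})Q_{\omega/2}u+\sum G_\omega(Q_\omega-Q_{\omega/2})u .
\end{split}
\end{equation}
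Split $Q_\omega-Q_{\omega/2}=\sum Q_\nu$ by a partition of unity at scale $\omega$ in the parameters, and put $u_\nu=G_\omega Q_\nu u$. These functions have the stated properties. It remains to bound the first three terms of \eqref{eq:Telescope} by Lemma \ref{lem:Free}.

By \eqref{eq:Commutators}, $\|(P-P^+)G_{\omega_0}Q_{\omega_0}\|\lesssim\omega_0^2\lessapprox h/\ell$. This settles the second term. In the third term,
\[
G_\omega-G_{\omega/2}=\tilde\chi\big(\tfrac{x_3}{\omega\ell}\big)\chi\big(\tfrac{hD_3}\omega\big)+\chi\big(\tfrac{2x_3}{\omega\ell}\big)\tilde\chi\big(\tfrac{hD_3}\omega\big).
\]
The first summand vanishes near $x_3=0$, so its part in $x_3>0$ is bounded in $\|\cdot\|^+_\ell$.

Let $w$ be the contribution of the second summand for one sign of $\xi_3$. Apply Lemma \ref{lem:Flux} with $\psi=x_3$ and $\beta(x_3/d)$, where $\beta$ is Schwartz with compact spectrum and $d\ge d_0=C/(\lambda\omega)$. Then $\beta(x_3/d)w$ still has $\pm\xi_3\sim\omega$, so
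\begin{equation}\label{eq:Smoothing}
\|w\|^2_{L^2(|x_3|\le2d)}+\omega^{-2}\|hD_3w\|^2_{L^2(|x_3|\le2d)}\lesssim d/\omega .
\end{equation}
It follows that $\|1_{x_3>0}\tilde\chi(x_3/d)w\|^+_{d/\omega}\lesssim1$ for $d_0<d\lesssim\omega\ell$. Likewise $\|\chi(x_3/d_0)w\|^+_{d_0/\omega}\lesssim1$, because $P-P^+$ contributes only $O(d_0\omega/\ell)\|u\|$. Summation over dyadic $d$ costs a logarithm.

In the first term of \eqref{eq:Telescope}, the parts with $|x_3|\gtrsim\ell$, or with $|\xi_3|\sim1$ and $|\xi_*|\lesssim1$, are treated in the same way. On the rest $P$ is elliptic, so the rest is $O(h\ell^{-1/2})$ in $L^2H^2_h$ and is bounded in $\|\cdot\|_\ell^+$.
\end{proof}

\subsection{Induction on scales}
Call a tube \emph{regular} if $k_\Gamma(s)=k_\Gamma(0)(1+O(\varrho))$ for $|s|\le5\ell$. We then normalize $\omega_\nu=\ell|k_\Gamma(0)|$.

\begin{proposition}\label{prop:Regular}
Let $u_\nu$ be as in Lemma \ref{lem:Tubes}, with $\nu$ running through regular $\omega$-tubes. There is a function $u^\flat$ of the same parity with
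\[
\|u^\flat\|_{\lambda^{-\epsilon}\ell}\lesssim\lambda^{-\epsilon/2},\qquad\Big\|\sum u_\nu-u^\flat\Big\|_S\lessapprox1 .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:Scalar}, given Proposition \ref{prop:Regular}]
Let $C(\ell)$ be the best constant in $\|u\|_S\le C(\ell)\|u\|_\ell$ for even or odd $u$. Ellipticity at high frequencies and Bernstein's inequality give $C(\ell)\lesssim(\lambda\ell)^{1/2}$. Also $C(1)\le\lambda^{\epsilon/2}C(\lambda^{-\epsilon})$. We claim that
\begin{equation}\label{eq:Recursion}
C(\ell)\lesssim(\log\lambda)\,C(\varrho\ell)+C(\lambda^{-\epsilon}\varrho^2\ell)+\lambda^{C\epsilon}\qquad(\lambda^{-1+10\epsilon}\le\ell\le\lambda^{-\epsilon}).
\end{equation}
The number of iterations needed to reach $\ell<\lambda^{-1+10\epsilon}$ depends only on $\epsilon$. So \eqref{eq:Recursion} gives $C(1)\lessapprox1$, which suffices.

A partition of unity $(\psi_B)$ at scale $\ell$ in $x_*$ satisfies $\|u\|_S^2\lesssim\sum\|\psi_Bu\|_S^2$ and $\sum\|\psi_Bu\|_\ell^2\lesssim\|u\|^2_\ell$. Hence we may assume that $u$ is as in Lemma \ref{lem:Tubes}.

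On $|s|\le5\ell$, $k_{\Gamma_\nu}$ differs from its Taylor polynomial $\pi_\nu$ of degree $m$ by $O(\lambda^{-2})$, while $\kappa(\Gamma_\nu)\gtrsim\lambda^{-1/2}$. Let $\beta_\nu(s_\Gamma)$ be a cutoff at scale $\varrho\ell$ that equals one within distance $\varrho\ell$ of the real parts of the zeros of $\pi_\nu$. Lemma \ref{lem:Flux} with $\psi=s_\Gamma$ gives $\|\beta_\nu u_\nu\|^2\lesssim\varrho\ell\|u_\nu\|_\ell^2$. The same bound on a slightly larger set controls $[P,\beta_\nu]u_\nu$. Thus $\|\beta_\nu u_\nu\|_{\varrho\ell}\lesssim\|u_\nu\|_\ell$. By \eqref{eq:Orthogonality}, $\sum_{\omega,\nu}\beta_\nu u_\nu$ produces the first term of \eqref{eq:Recursion}.

Let $u'=\sum_{\omega,\nu}(1-\beta_\nu)u_\nu$ and $\ell'=\varrho^2\ell$. Then $\|u'\|_{\ell'}\lesssim\varrho^{-1}\log\lambda$. Localize $u'$ to $\ell'$-balls and apply Lemma \ref{lem:Tubes} again. A new piece is negligible unless its symbol meets the support of some $(1-\beta_\nu)q_\nu$. Within $\varrho\ell/2$ of the support of $1-\beta_\nu$, factorization of $\pi_\nu$ gives
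\[
|\pi_\nu|\gtrsim\varrho^m\kappa(\Gamma_\nu),\qquad|\pi_\nu'/\pi_\nu|\lesssim(\varrho\ell)^{-1}.
\]
Across the tube $\nu$, $k_\Gamma$ varies by $O(\ell\kappa(\Gamma_\nu))$, and $\ell\le\varrho^{m+1}$. Across the new tube, its relative variation is $O(\ell')$. Therefore every non-negligible new tube is regular. Since $\lambda^{-\epsilon/2}\varrho^{-1}\log^2\lambda\lesssim1$, Proposition \ref{prop:Regular} gives the other two terms of \eqref{eq:Recursion}.
\end{proof}

\section{Conjugating to the Friedlander model}\label{section:Model}

\subsection{The phases}
Fix a regular tube, and let $\pm$ be the sign of $k_\Gamma(0)$. We fix $\tau$ and, except in \eqref{eq:Gliding}, write $\hbar$ for $\hbar/\tau$ in this section. We denote the actions of $\omega^{-2}P$ and $\omega^{-2}P^+$ on $U_\tau$ again by $P$ and $P^+$. Then $\|u\|_{r\ell}$ corresponds to $r^{-1/2}\|U\|+r^{1/2}\hbar^{-1}\|PU\|$, up to a factor independent of $r$.

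In Fermi coordinates, $g^{ss}=1+x_3k_\Gamma+O(x_3^2+y_\Gamma^2)$, $g^{sy}=O(x_3)$, and $g^{yy}=1+O(x_3)$. We insert \eqref{eq:TubeCoordinates} and use Taylor's formula. On bounded sets, up to $O(\lambda^{-10})$ in $C^\infty$, the principal symbol of $P^+$ is
\[
p=p_0+\varrho p_1,\qquad p_0=\xi^2+\eta^2+2\sigma\pm x .
\]
Here $p_1(z,\sigma,\eta)$ is a polynomial of bounded degree with bounded coefficients, of degree at most two in $(\sigma,\eta)$. Put $a=-2\sigma-\eta^2$.

\begin{lemma}\label{lem:Phases}
There are real polynomials $\phi,X,e$ in $(z,a,\eta)$ of bounded degree with
\begin{equation}\label{eq:PhaseStructure}
\phi=y\eta-\tfrac s2(a+\eta^2)+O(\varrho),\qquad X=x(1+O(\varrho)),\qquad\partial_x\phi|_{x=0}=0,
\end{equation}
and $e=1+O(\varrho)$, such that $S=\phi+\xi X$ satisfies
\begin{equation}\label{eq:Eikonal}
p(z,\partial_zS)=e\,(\xi^2\pm X-a)+O(\lambda^{-10}).
\end{equation}
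The error terms are understood coefficientwise.
\end{lemma}

\begin{proof}
The left side of \eqref{eq:Eikonal} is quadratic in $\xi$. Let $e$ be its leading coefficient. Two equations remain. With $\mathcal L=\partial_s+\eta\partial_y$, their linearization at $\varrho=0$ is
\[
\partial_x\phi_1+\mathcal LX_1=f_1,\qquad2\mathcal L\phi_1\mp(2x\partial_x+1)X_1+2a\partial_xX_1=f_2,\qquad X_1|_{x=0}=0 .
\]
The first equation gives $\phi_1=c(s,y,a,\eta)+\int_0^x(f_1-\mathcal LX_1)$. The second becomes
\[
2\mathcal Lc\mp(2x\partial_x+1)X_1+2a\partial_xX_1-2\mathcal L^2\int_0^xX_1=f_3 .
\]
Regard $\mathcal Lc+X_1$ as the unknown. It is an arbitrary polynomial, since $\mathcal L$ is onto. The first two terms act diagonally and invertibly on monomials, and the last two lower the degree in $z$. So the linearized system is solvable in polynomials.

Each correction gains a factor $\varrho$, and boundedly many corrections give \eqref{eq:Eikonal}. The coefficient of $\xi$ at $x=0$ shows that $\partial_x\phi|_{x=0}=O(\lambda^{-10})$. We delete this term from $\phi$.
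\end{proof}

\subsection{The conjugation}
For an amplitude $b\in C_c^\infty$ let
\[
W_b^+V=(2\pi\hbar)^{-3}\int e^{iS(z,\zeta)/\hbar}b(z,\zeta)\hat V(\zeta)\,d\zeta,\qquad W_b=1_{x>0}W_b^++1_{x<0}W_b^-,
\]
where $W_b^-$ is the conjugate of $W_b^+$ by $x\mapsto-x$. These operators are bounded on $L^2$, and $W_b$ preserves parity. By \eqref{eq:PhaseStructure}, the phases of $W_b^\pm$ differ by $O(x^2)$.

Consider the kernel of $W_b^+$ in $(x,x')$, with values in the operators on $L^2_{s,y}$. If $xx'\le0$, then $|X-x'|\sim|x|+|x'|$. Integration by parts in $\xi$ bounds the kernel by
\begin{equation}\label{eq:Hankel}
C_k\,\hbar^{-1}\big(1+(|x|+|x'|)/\hbar\big)^{-k}\qquad(xx'\le0,\ k\ge0).
\end{equation}
Let $P_0^+$ be the quantization of $p_0$, and $P_0$ the same operator with $|x|$ in place of $x$. By \eqref{eq:Eikonal}, the identity $X=\partial_\xi S$, and \eqref{eq:Hankel}, we have in operator norm
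\begin{equation}\label{eq:Intertwine}
P^+W_b^+=W_{eb}^+P_0^++O(\hbar),\qquad PW_b=W_{eb}P_0+O(\hbar)\ \text{ on }\{x\ne0\}.
\end{equation}
Fix $b_0=\chi(|z|/C)\chi(|\zeta|/C)$ with $C$ large, and put $W=W_{b_0}$, $W^+=W_{b_0}^+$. Then $WV$ is $C^1$ across $x=0$, so the second identity holds for $W$ on all of $\R^3$.

\begin{lemma}\label{lem:Inverse}
Let $U$ be localized like $u_\nu$ in Lemma \ref{lem:Tubes}, with $\|U\|+\hbar^{-1}\|PU\|\le1$. There is $V$ of the same parity, microlocalized in a bounded set, with
\[
\|V\|+\hbar^{-1}\|P_0V\|\lesssim1,\qquad\|U-WV\|\lesssim\hbar^{1/2}.
\]
\end{lemma}

\begin{proof}
On the microsupport of $U$ the symbol of $P$ is $g^{ss}(2\sigma+\omega^2\sigma^2)+O(1)$, with coefficients smooth in $s$. By ellipticity, the part of $U$ with $|\sigma|\gg1$ is $O(\hbar)$.

Let $b_1=b_0|\det\partial_z\partial_\zeta S|$ and $V=W_{b_1}^*U$. The determinant is independent of $\xi$ at $x=0$. The operator $W^+(W_{b_1}^+)^*$ is pseudo-differential, with principal symbol one on a large ball. Hence, on $x>0$,
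\[
WV=U+O(\hbar)+W^+(W^-_{b_1}-W^+_{b_1})^*1_{x<0}U .
\]
The kernel of the last term obeys \eqref{eq:Hankel}, so only $|x|+|x'|\le\hbar^{3/4}$ matters. There the phases of $W_{b_1}^\pm$ differ by $O(\hbar^{3/2})$ and the amplitudes by $O(\hbar^{3/4})$. The last term is therefore $O(\hbar^{1/2})$.

For a test function $f$, \eqref{eq:Intertwine} and Green's formula on each half-space give
\[
\langle V,P_0f\rangle=\langle PU,W_{b_1/e}f\rangle+O(\hbar)\|f\|+O(\hbar^2)\big\|U|_{x=0}\big\|\,\big\|[\partial_xW_{b_1/e}f]\big\| .
\]
The jump $[\,\cdot\,]$ at $x=0$ comes from the amplitude alone. Since $\xi$ is bounded, the last two norms are $O(\hbar^{-1/2})$ and $O(\hbar^{-1/2})\|f\|$. Thus $\|P_0V\|\lesssim\hbar$.
\end{proof}

The remainder $U-WV$ has norm $O(\lambda^{-\epsilon})$, and its image under $P$ is $O(\hbar)$. By \eqref{eq:Orthogonality}, all remainders with these two properties can be put into $u^\flat$. It remains to estimate $WV$ on $x>0$.

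\subsection{Concave tubes}
Let the sign be $-$. We cut off $V$ to $|x|\le C$, with negligible error, and take the Fourier transform in $(s,y)$. Then $((\hbar D_x)^2-x-a)V=f$ on $x>0$, with the Dirichlet or Neumann condition.

Put $A=\mathrm{Bi}+i\Ai$ and $Z=-\hbar^{-2/3}(x+a)$, and let $Z_0$ be the value of $Z$ at $x=0$. For $x\le x'$ the outgoing Green function is a constant times
\[
\hbar^{-4/3}\big(\Ai(Z)-cA(Z)\big)A(Z'),\qquad c=\frac{\Ai}{A}(Z_0)\ \text{ or }\ c=\frac{\Ai'}{A'}(Z_0).
\]
Let $\vartheta=(|x+a|+\hbar^{2/3})^{1/2}$. Since $Z'\le Z\le Z_0$, the Airy asymptotics \cite[\S9.7]{DLMF} give
\[
\vartheta^{1/2}|V|+\vartheta^{-1/2}|\hbar\partial_xV|\lesssim\hbar^{-1}\int_0^C\vartheta^{-1/2}|f|\,dx'\lesssim\hbar^{-1}\|f\|_{L^2_x}.
\]
Localize dyadically to $|a|+\hbar^{2/3}\sim\theta^2$, and put $\Theta=\theta+d^{1/2}$. Integration yields the analogue of \eqref{eq:Smoothing},
\[
\|V_\theta\|^2_{L^2(|x|\le2d)}+\Theta^{-2}\|\hbar D_xV_\theta\|^2_{L^2(|x|\le2d)}\lesssim d/\Theta .
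\]

Let $V_{\theta,d}=\chi(x/d)V_\theta$ for $d=d_0\sim\lambda^\epsilon\hbar/\theta$, and $V_{\theta,d}=1_{x>0}\tilde\chi(x/d)V_\theta$ for larger dyadic $d$. With $r=d/\Theta$ we obtain
\[
r^{-1/2}\|V_{\theta,d}\|+r^{1/2}\hbar^{-1}\|P_0^+V_{\theta,d}\|\lessapprox1 .
\]
For $d=d_0$ we have used that $P_0^+-P_0$ contributes $d_0^2/(\hbar\theta)\lessapprox1$. By \eqref{eq:Hankel}, $WV=\sum W^+V_{\theta,d}$ on $x>0$ up to a negligible term. For fixed $(\theta,d)$ we use \eqref{eq:Intertwine}, sum over the tubes by \eqref{eq:Orthogonality}, and apply Lemma \ref{lem:Free}. This proves Proposition \ref{prop:Regular} for concave tubes.

\subsection{Convex tubes}
Let the sign be $+$. The part of $V$ in the spectral region $|P_0|>\lambda^\epsilon\hbar$ has norm $O(\lambda^{-\epsilon})$, and its image under $W$ goes into $u^\flat$. We expand the rest, again called $V$, in the normalized eigenfunctions of $(\hbar D_x)^2+|x|$ of the given parity. On $x>0$ these are
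\[
e_j=c_j\Ai(\hbar^{-2/3}(x-a_j)),\qquad a_j=\mathsf a_j\hbar^{2/3},\qquad c_j^2\sim\hbar^{-1/3}a_j^{-1/2},
\]
where the $-\mathsf a_j$ are the zeros of $\Ai$ or of $\Ai'$. Only $a_j\lesssim1$ occur, and $a_{j+1}-a_j\sim\hbar a_j^{-1/2}$.

Let $\tilde e_j$ be given by the same formula on all of $\R$, and let $\tilde V$ be the corresponding extension of $V|_{x>0}$. The functions $e_j,\tilde e_j$ are $O(\hbar^{-1/3})$ and have the same Cauchy data at $0$. Their differential equations give $|e_j-\tilde e_j|\lesssim\hbar^{-7/3}|x|^3$. The supports in $a$ of different modes overlap $O(\lambda^\epsilon)$ times, so $\|(V-\tilde V)(x)\|_{L^2_{s,y}}\lessapprox\hbar^{-7/3}|x|^3$.

By \eqref{eq:Hankel}, only the part of $V-\tilde V$ in $|x|\le\lambda^\epsilon\hbar$ affects $WV$ on $x>0$. This part has norm $\lessapprox\hbar$, and $P^+W^+$ is bounded. So Lemma \ref{lem:Free} and \eqref{eq:Orthogonality} dispose of it.

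Next, $\tilde V$ is an integral over $|\varsigma|\lesssim\lambda^\epsilon$ of waves whose $j$th mode is supported on $a=a_j-\varsigma(\lambda\omega^2\ell)^{-1}$. By Minkowski's inequality we may fix $\varsigma$. We absorb the shift in $a$ into $\phi$, $X$, and $e$. Then \eqref{eq:PhaseStructure} persists, and \eqref{eq:Eikonal} holds with error $O(\lambda^\epsilon\hbar)$.

Finally we insert the integral formula for $\Ai$, restore $\tau$, and decompose dyadically in $a_j\sim\theta^2$ and $|\xi|\sim\alpha$. This writes $W^+\tilde V$ as a sum of $O(\log^2\lambda)$ \emph{gliding waves}
\begin{equation}\label{eq:Gliding}
\begin{gathered}
\cT_\nu F=\hbar^{-\frac32}\theta^{-\frac12}\sum_j\int e^{i\tau(v+\Psi(z,\xi,a_j,\eta))/\hbar}\,b\,\chi_\alpha(\xi)\tilde\chi\Big(\frac{a_j}{\theta^2}\Big)F_j(\tau,\eta)\,d\xi\,d\eta\,d\tau,\\
\Psi=\phi+\tfrac13\xi^3+\xi(X-a),\qquad a_j=\mathsf a_j(\hbar/\tau)^{2/3}.
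\end{gathered}
\end{equation}
Here $b(z,\xi,a_j,\eta,\tau)$ is bounded in $C_c^\infty$ and supported in $\tau\sim1$. The parameters satisfy $\hbar^{1/3}\lesssim\theta\lesssim1$ and $\alpha_0\le\alpha\lesssim1$, with $\alpha_0\sim\lambda^\epsilon\hbar^{1/3}$. The cutoff $\chi_\alpha$ is $\chi(\xi/\alpha)$ for $\alpha=\alpha_0$, and otherwise $\tilde\chi(\xi/\alpha)$ restricted to a half-line.

The Jacobian of \eqref{eq:TubeCoordinates} is $\sim\omega^4\ell^4$. Hence Proposition \ref{prop:Regular} follows from the next statement, which is proved in Sections \ref{section:Kernel} and \ref{section:Conclusion}.

\begin{proposition}\label{prop:Gliding}
Let $\cT F=\omega^{-2}\ell^{-3/2}\sum_\nu\cT_\nu F_\nu$ and $\|F\|^2=\sum_{\nu,j}\|F_{\nu,j}\|_{L^2}^2$. Then $\|\cT F\|_S\lessapprox\|F\|$.
\end{proposition}

\section{Kernel estimates for gliding waves}\label{section:Kernel}

Since $\partial_\xi\Psi=\xi^2+X-a$, a gliding wave is negligible at $x\ge0$ unless $\alpha^2+x\lesssim\theta^2+\alpha_0^2$. We assume this from now on.

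Decompose the kernel of $\cT\cT^*$ smoothly into $O(\log\lambda)$ pieces $\cK_N$ supported in $|x_*-x_*'|\sim r\ell$, where
\[
r=N\theta,\qquad M=N/\theta=r/\theta^2,\qquad N\ge\lambda^{4\epsilon}\text{ dyadic}.
\]
The first piece also covers all smaller distances. One may think of $N$ as the number of reflections.

\subsection{Bounds from the estimates without boundary}

\begin{lemma}\label{lem:Local}
We have $\|\cK_N\|_{L^2\to L^2}\lessapprox N\alpha\ell$. For $(p,q)$ as in Lemma \ref{lem:Free}, $\|\cK_N\|_{L^{p'}L^{q'}\to L^pL^q}\lessapprox N\lambda^{2\gamma}$.
\end{lemma}

\begin{proof}
Let $\psi(x_*)$ be a cutoff to a ball of radius $r\ell$. In each tube it is dominated by a cutoff to an $s$-interval of length $\sim r$. Since $|a_j-a_{j'}|\sim\hbar|j-j'|/\theta$, modes with $|j-j'|\ge\lambda^\epsilon$ are almost orthogonal there, by integration by parts in $z$. For one mode, use Plancherel's theorem in $v$ and Lemma \ref{lem:L2} in $(x,y;\xi,\eta)$ at fixed $s$. With \eqref{eq:Orthogonality} we get $\|\psi\cT F\|^2\lessapprox\ell r\theta^{-1}\alpha\|F\|^2$.

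By \eqref{eq:Eikonal}, $p(z,\partial_z\Psi)=e\,\partial_\xi\Psi+O(\lambda^\epsilon\hbar)$. Integration by parts in $\xi$ shows that the rescaled operator $P^+$ maps $\cT_\nu F$ to $\lambda^\epsilon\hbar/\alpha$ times a sum of waves of the same form. Since $\alpha\lesssim r$, it follows that $\|\psi\cT F\|^+_{\alpha\ell}\lessapprox N^{1/2}\|F\|$.

Now apply Lemma \ref{lem:Free}. The cutoff defining $\cK_N$ couples only neighbouring balls, and its Fourier transform is bounded in $L^1$. Summation over the balls gives both claims.
\end{proof}

This settles the first piece. For the others, $r\lesssim1$, so $\theta\lesssim1/N$.

\subsection{Pointwise bounds}
Up to bounded factors, the kernel of $\cT\cT^*$ is $\lambda^3\omega^2\sum_\nu K_\nu$, where
\begin{equation}\label{eq:Modes}
K_\nu=\theta^{-1}\sum_j\int e^{i\tau(v-v'+\Phi)/\hbar}\,\mathsf b\,\Big|_{a=a_j}\,d\xi\,d\xi'\,d\eta\,d\tau .
\end{equation}
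Here $\Phi=\Psi(z,\xi,a,\eta)-\Psi(z',\xi',a,\eta)$, and $\mathsf b$ is the product of the amplitudes. Put
\[
\varphi(a,\eta)=\phi(z,a,\eta)-\phi(z',a,\eta)=(y-y')\eta-\tfrac12(s-s')(a+\eta^2)+O(\varrho|z-z'|).
\]
We have $x,x',|\xi|,|\xi'|\ll r$. By integration by parts in $\eta$ and $\tau$, $K_\nu$ is negligible on the support of $\cK_N$ unless
\begin{equation}\label{eq:Position}
|z-z'|\sim|s-s'|\sim r,\qquad|v-v'|\lesssim r .
\end{equation}
In that case $|t-t'|\sim r\ell$, and the geodesic from the earlier to the later point has parameters within $O(\omega)$ of those of $\Gamma_\nu$. In particular, \emph{only $O(1)$ tubes contribute at each pair of points}.

Since $|\partial_\eta^2\Phi|\sim r$, stationary phase in $\eta$ gives a factor $(\hbar/r)^{1/2}$ and the phase
\begin{equation}\label{eq:Reduced}
\tilde\Phi=\tfrac13(\xi^3-\xi'^3)-a(\xi-\xi')+rH(a,x\xi/r,x'\xi'/r).
\end{equation}
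The function $H$ depends on $z,z'$ and has bounded derivatives in the three displayed variables. Moreover $|\partial_aH|\sim1$.

There is a second representation if $N\le\theta^3/\hbar$. We have $\mathsf L(\mathsf a_j)=2\pi j$ for a smooth function $\mathsf L(\mathsf a)=\frac43\mathsf a^{3/2}+c+O(\mathsf a^{-3/2})$ whose remainder is a symbol \cite[\S9.8]{DLMF}. Poisson summation in $j$ gives $K_\nu=\sum_{n\in\mathbb Z}K_{\nu,n}$, with
\begin{equation}\label{eq:Poisson}
K_{\nu,n}=\hbar^{-1}\int e^{i\tau(v-v'+\Phi_n)/\hbar}\,\mathsf b_n\,d\xi\,d\xi'\,da\,d\eta\,d\tau,\qquad\Phi_n=\Phi+\tfrac43na^{3/2}.
\end{equation}
By integration by parts in $a$, only $|n|\sim N$ matters. Then $\mathsf b_n$ is $\mathsf b$ times a function of $(a/\theta^2,\tau)$ with bounded derivatives.

Fix a large constant $C_0$. We distinguish \emph{Case I}, $M\alpha>C_0$, and \emph{Case II}, $M\alpha\le C_0$. In Case II we have $N^3\lesssim\theta^3/\hbar$, so \eqref{eq:Poisson} is available.

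\begin{lemma}\label{lem:Support}
Suppose $N\le\theta^3/\hbar$ and $\alpha\ll\theta$. Put $\bar\alpha=\max(\alpha,(MN)^{-1})$ and $w=\bar\alpha+M\bar\alpha^2$. Given $z,z'$, define $(a,\eta)$ by
\begin{equation}\label{eq:E0}
X(z,a,\eta)=a,\qquad\partial_\eta\varphi(a,\eta)=0 .
\end{equation}
Then $K_{\nu,n}$ is negligible unless $a\sim\theta^2$ and, at $(a,\eta)$,
\begin{align}
X(z',a,\eta)-a&=O(\bar\alpha^2),\label{eq:E1}\\
\partial_a\varphi+2n\sqrt a&=O(w),\label{eq:E2}\\
v-v'+\varphi-\tfrac23a\,\partial_a\varphi&=O(\theta^2w).\label{eq:E3}
\end{align}
With $\dist$ the distance in the boundary surface, these relations imply
\begin{equation}\label{eq:E4}
|t-t'|=\dist(x_*,x_*')+O(\omega^2\theta^2r\ell).
\end{equation}
\end{lemma}

\begin{proof}
Write $a_0$ for the value in \eqref{eq:E0}, and $\eta(a)$ for the critical point of $\varphi(a,\cdot)$. Then
\[
\partial_\xi\tilde\Phi=\xi^2+X(z,a,\eta(a))-a+O(\theta^4\alpha/r),
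\]
and $\theta^4/r\lesssim\bar\alpha$. Since $\alpha^3\gtrsim\lambda^{3\epsilon}\hbar$, integration by parts in $\xi$ localizes to $|a-a_0|\lesssim\bar\alpha^2$. Integration by parts in $\xi'$ then gives \eqref{eq:E1}.

On the remaining set, $\tilde\Phi+\frac43na^{3/2}$ has $a$-derivative $(\partial_a\varphi+2n\sqrt a)|_{a_0}+O(w)$. This gives \eqref{eq:E2}. The phase itself then equals $(\varphi+\frac43na^{3/2})|_{a_0}+O(\bar\alpha^2w)$. Integrating by parts in $\tau$ and eliminating $n$ by \eqref{eq:E2}, we get \eqref{eq:E3}.

Replacing $a,x,x'$ by $0$ changes the critical value of $\varphi$ by $O(\theta^2r)$, because $\partial_x\phi=O(x)$. Let $\psi=s_\Gamma+\omega^2\ell\,\phi(0,s,y,0,\eta)$, with $\eta$ the new critical point. By \eqref{eq:E3},
\[
t-t'=\psi(x_*)-\psi(x_*')+O(\omega^2\theta^2r\ell).
\]
By \eqref{eq:Eikonal}, $|\nabla\psi|^2-1$ and its $\eta$-derivative are $O(\omega^2\lambda^\epsilon\hbar)=O(\omega^2\theta^2)$. This bounds $|\psi(x_*)-\psi(x_*')|$ above by the distance, up to the stated error. Conversely, both points lie on one level curve of $\partial_\eta\psi$. As $|\nabla\partial_\eta\psi|\sim\omega$, this curve makes an angle $O(\omega\theta^2)$ with $\nabla\psi$. Its length gives the reverse inequality.
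\end{proof}

In Case II we have $w\lesssim1/M\ll\theta$. So by \eqref{eq:E2} only one $n$ contributes at each pair of points.

\begin{lemma}\label{lem:Pointwise}
In Case I, $|K_\nu|\lessapprox\hbar/(N\alpha)$. In Case II,
\[
|K_\nu|\lessapprox\Big(\frac\hbar r\Big)^{\frac12}\Big(\frac\hbar M\Big)^{\frac14},\qquad\text{and}\qquad|K_\nu|\lessapprox\Big(\frac\hbar r\Big)^{\frac12}\Big(\frac\hbar{M\alpha}\Big)^{\frac13}\quad\text{if }M\alpha\ge\frac1N .
\]
\end{lemma}

\begin{proof}
\emph{Case I.} We estimate each of the $O(\theta^3/\hbar)$ terms in \eqref{eq:Modes}. Along $a=\mathsf a_j(\hbar/\tau)^{2/3}$,
\[
\partial_\tau^2(\tau\tilde\Phi)=-\frac{2a}{9\tau}\partial_a\tilde\Phi+\frac{4a^2}{9\tau}\partial_a^2\tilde\Phi ,
\]
which has size $r\theta^2$. Stationary phase in $\tau$ leaves an integral in $(\xi,\xi')$, with total prefactor
\[
\theta^{-1}\cdot\theta^3\hbar^{-1}\cdot(\hbar/r)^{1/2}\big(\hbar/(r\theta^2)\big)^{1/2}=1/N .
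\]
If $\alpha=\alpha_0$, this integral is $O(\alpha^2)\lessapprox\hbar/\alpha$.

Otherwise $x,x'\lesssim\theta^2$ and $\alpha\lesssim\theta$. Apart from a term $c\tau$, the phase is $r\theta^2$ times a function with bounded derivatives of $\tau$ and of
\[
\big(\xi/r,\ \xi'/r,\ (\xi^3-\xi'^3)/(3r\theta^2)\big)=O(\alpha/r).
\]
Expand the critical value in these three variables. It equals an affine function of $(\xi,\xi')$, plus $\frac13\tau_0(\xi^3-\xi'^3)$ with $\tau_0\sim1$, plus a remainder whose derivatives of order $k$ are $O(M^{-1}\alpha^{2-k})$. Since $M\alpha>C_0$, the phase is nondegenerate at scale $\alpha$, and the integral is $O(\hbar/\alpha)$.

\emph{Case II.} Fix $n$ and $\tau$ in \eqref{eq:Poisson}. As in Lemma \ref{lem:Support}, we may localize to $|a-a_0|\lesssim M^{-2}$. Put
\[
\xi=\xi_1/M,\qquad\xi'=\xi_1'/M,\qquad a=a_0+a_1/M^2,\qquad\Lambda=(M^3\hbar)^{-1}\gtrsim\lambda^{3\epsilon}.
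\]
By \eqref{eq:Reduced}, up to affine terms and an error $O(N^{-2})$ in $C^\infty$,
\begin{equation}\label{eq:Swallowtail}
M^3\big(\tilde\Phi+\tfrac43na^{3/2}\big)=\tfrac13(\xi_1^3-\xi_1'^3)-a_1(\xi_1-\xi_1')+\tfrac12ca_1^2,
\end{equation}
where $c=n/(M\sqrt{a_0})$ and $|c|\sim1$. With $J=1+2c\xi_1'$, the Hessian determinant of the right side is
\[
\Delta_0=2\xi_1'-2\xi_1J .
\]
Use a fixed fine partition of unity. Where $|J|$ is small, $|\Delta_0|\gtrsim1$, and the contribution is $O((\hbar/r)^{1/2}M^{-1}\Lambda^{-1/2})$.

Where $|J|\gtrsim1$, stationary phase in $(\xi_1',a_1)$ leaves
\begin{equation}\label{eq:OneDimensional}
(\hbar/r)^{1/2}M^{-1}\int e^{i\tau\Lambda f(\xi_1)}\tilde b(\xi_1)\,d\xi_1 .
\end{equation}
Here $\tilde b$ has bounded variation and is supported in an interval of length $O(M\alpha)$. For the right side of \eqref{eq:Swallowtail}, $d\xi_1=J\,d\xi_1'$ and $da_1=2\xi_1'\,d\xi_1'$ along the critical curve. Hence, up to $O(N^{-2})$,
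\[
f''=2\xi_1-2\xi_1'/J,\qquad f'''=2-2J^{-3},\qquad f''''=12cJ^{-5}.
\]
As $|f''''|\gtrsim1$, van der Corput's lemma bounds the integral in \eqref{eq:OneDimensional} by $\Lambda^{-1/4}$. If $\alpha>\alpha_0$ and $M\alpha\ge1/N$, then $|f'''|\gtrsim|\xi_1'|\sim M\alpha$, which gives $(\Lambda M\alpha)^{-1/3}$. If $\alpha=\alpha_0$, the trivial bound is $M\alpha\lessapprox\Lambda^{-1/3}$. These are the stated estimates.
\end{proof}

\section{Conclusion of the proof}\label{section:Conclusion}

\subsection{The $L^4$ estimate}
We have to show $\|\cK_N\|_{L^{4/3}\to L^4}\lessapprox\lambda$. In Case I, Lemmas \ref{lem:Local} and \ref{lem:Pointwise} give
\[
\|\cK_N\|_{L^2\to L^2}\|\cK_N\|_{L^1\to L^\infty}\lessapprox N\alpha\ell\cdot\lambda^3\omega^2\frac\hbar{N\alpha}\sim\lambda^2,
\]
and interpolation concludes. In Case II we decompose according to the size of the Hessian.

Let $|x|\lesssim\theta$, $a\sim\theta^2$, and $|\xi|,|\xi'|\lesssim1/M$. By \eqref{eq:PhaseStructure}, the equations $\partial_{\xi',a,\eta}\Phi_n=0$ determine $z'=Z'(z,\xi,\xi',a,\eta)$. The difference $Z'-z$ and its derivatives in $(a/\theta^2,\eta)$ are $O(r)$, and its $s$-component has size $r$. Let $\Delta$ be the Hessian determinant of $M^3\Phi_n$ in the variables $(\xi_1,\xi_1',a_1,(M^3r)^{1/2}\eta)$, evaluated at $z'=Z'$. Thus $\Delta$ does not depend on $z'$.

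Up to sign, the nonzero entries of this Hessian are
\[
2\xi_1,\quad2\xi_1',\quad\partial_aX-1,\quad\frac{\partial_\eta X}\theta,\quad\frac{\partial_a^2\Phi_n}M,\quad\frac{\partial_a\partial_\eta\Phi}N,\quad\frac{\partial_\eta^2\Phi}r,
\]
with $X$ taken at $z$ or $Z'$. So $\Delta$ has bounded derivatives in $(z/\theta,\xi_1,\xi_1',a/\theta^2,\eta)$. Moreover,
\[
\Delta=r^{-1}(\partial_\eta^2\Phi)\,\Delta_0+O(\varrho+N^{-1})\quad\text{in }C^1_{\xi_1'},
\]
now with $c=n/(M\sqrt a)$. Since $J\partial_{\xi_1'}\Delta_0=2(1+c\Delta_0)$, we have $|\partial_{\xi_1'}\Delta|\gtrsim1$ where $|\Delta|$ is small. Consequently,
\begin{equation}\label{eq:Sublevel}
|\{\xi':|\Delta|\le2D\}|\lesssim D/M .
\end{equation}

For dyadic $D$ with $\lambda^\epsilon\Lambda^{-1/2}\le D\lesssim1$, define $K_{\nu,n}^D$ by inserting $\tilde\chi(\Delta/D)$ into \eqref{eq:Poisson}. For the smallest $D$, insert $\chi(\Delta/D)$. Let $\cK_N^D$ be the corresponding part of $\cK_N$.

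\emph{The pointwise bound.} The proofs of Lemmas \ref{lem:Support} and \ref{lem:Pointwise}, with the localization $|a-a_0|\lesssim M^{-2}$, tolerate this cutoff. So $O(1)$ pairs $(\nu,n)$ contribute at each pair of points. The region of small $|J|$ occurs only for $D\sim1$. On the critical curve in \eqref{eq:OneDimensional} we have $z'=Z'$, so $\Delta$ is $f''$ times a smooth function of size one. As $|f''''|\gtrsim1$, $f''$ has $O(1)$ intervals of monotonicity, and the amplitude still has bounded variation. Van der Corput's lemma, of order two or, for the smallest $D$, of order four, gives
\[
|K_{\nu,n}^D|\lessapprox(\hbar/r)^{1/2}M^{-1}(\Lambda D)^{-1/2}=\hbar\,\theta^{-1}D^{-1/2}.
\]

\emph{The $L^2$ bound.} Fix $\tau$ by Plancherel's theorem in $v$. The operator with kernel $\hbar^{-3}K^D_{\nu,n}$ is a composition of three maps.
\begin{enumerate}
\item The $z'$-integral is bounded from $L^2_{z'}$ to $L^2_{\xi',a,\eta}$ by Lemma \ref{lem:L2}.
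\item Multiplication by $\chi_\alpha(\xi)$ and by bounded functions maps into $L^2_{\xi,a,\eta}(L^2_{\xi'})$ with norm $O(\alpha^{1/2})$.
\item The last map has the phase $\Psi(z,\xi,a,\eta)$ and an $L^2_{\xi'}$-valued amplitude, of size $(D/M)^{1/2}$ by \eqref{eq:Sublevel}. Lemma \ref{lem:L2} applies with $\delta_1\sim\theta D$ and $\delta_2\sim\theta^2D$, because $\theta^3D^2\ge N^3\hbar$.
\end{enumerate}
Since $\alpha\lesssim1/M$, the norm is $O(D^{1/2}/M)$. We sum over $n$, and over $\nu$ by \eqref{eq:Orthogonality}. In the original variables, $\|\cK_N^D\|_{L^2\to L^2}\lesssim\ell ND^{1/2}/M=\ell\theta D^{1/2}$.

The product of the two bounds for $\cK_N^D$ is again $\lessapprox\ell\lambda^3\omega^2\hbar\sim\lambda^2$. Interpolation and summation over $D$ prove the $L^4$ part of Proposition \ref{prop:Gliding}.

\subsection{An incidence bound}
Assume the hypotheses of Lemma \ref{lem:Support}. Let $E$ be a subset of a time interval of length $O(r\ell)$. For each $t\in E$ choose, measurably, a point in $\{x_3>0\}$. Call $(t,t')\in E^2$ a \emph{$\nu$-edge} if the two space-time points lie in the tube $\nu$ and satisfy \eqref{eq:Position} and the conditions of Lemma \ref{lem:Support} for some $|n|\sim N$. Measure time in units of $r\ell$. Let $L\lesssim1$ be the measure of $E$, and $I$ the measure of the set of all edges.

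\begin{lemma}\label{lem:Incidence}
With $\mathsf f=Nw/r$, we have for every $R\ge1$
\[
I\lesssim L^{5/3}(NR)^{-2/3}+R\,L^{3/2}\mathsf f^{1/2}+R\,L/N .
\]
\end{lemma}

\begin{proof}
The phases are polynomials of bounded degree. So for fixed $\nu$ and $n$ the relations \eqref{eq:E0}--\eqref{eq:E3} are semialgebraic of bounded complexity, and Lemma \ref{lem:Curve} allows us to differentiate them. In Steps 1 and 2 a dot denotes the derivative in $t/\ell$, and $\mathsf m$ is measured in this variable.

\emph{Step 1: neighbours in one direction.} Fix $(z',v')$, $n$, and an interval of length $O(\theta^2)$ for $\eta$. Let $\mathsf m$ be the measure of the times of all neighbours $(z,v)$ with these data. Put $\mathsf e=(w+r\theta^2)/\mathsf m$.

At the point given by Lemma \ref{lem:Curve}, $|\dot\eta|\lesssim\theta^2/\mathsf m$. By \eqref{eq:E1}, $|\dot a|\lesssim(\bar\alpha^2+\theta^4)/\mathsf m$. Hence $r|\dot\eta|+M|\dot a|\lesssim\mathsf e$. The matrix $\partial_z(X,\partial_a\phi,\partial_\eta\phi)$ is invertible, so \eqref{eq:E0} and \eqref{eq:E2} give $|\dot z|\lesssim\mathsf e$. Then \eqref{eq:E3} gives $|\dot v|\lesssim\mathsf e$. But $\dot s-\omega^2\dot v=1$, so $\mathsf m\lesssim w+r\theta^2$. After summation over $n$, the normalized measure is $O(\mathsf f+1/N)$.

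\emph{Step 2: common neighbours of two points.} Fix $(z_i,v_i)$ for $i=1,2$, and the integer $n_1$ of the first edge. Consider the common neighbours $(z',v')$ in $\nu$ whose edges satisfy $|\eta_1-\eta_2|\ge C_1\theta^2$, with $C_1$ large. We use \eqref{eq:E2} only for $i=1$. Let $\mathsf m$ be the measure of their times, $\mathsf e=w/\mathsf m$, and $U=|\dot z'|$.

Since $\partial_\eta X=O(\varrho\theta^2)$, \eqref{eq:E0} gives $|\dot\eta_i|\lesssim U/r$ and $|\dot a_i|\lesssim\varrho U/M$. Then \eqref{eq:E1}, \eqref{eq:E2}, and \eqref{eq:PhaseStructure} give
\[
|\dot x'|+|\dot s'|\lesssim\varrho U+\mathsf e .
\]
From \eqref{eq:E3} we obtain
\[
\dot v'+\partial_z\phi(z',a_i,\eta_i)\cdot\dot z'=O(\theta^2(U+\mathsf e)),\qquad i=1,2 .
\]
Subtract these relations and divide by $\eta_1-\eta_2$. As $|a_1-a_2|\lesssim\theta^2$,
\[
|\dot y'|\lesssim|\dot s'|+\varrho U+C_1^{-1}(U+\mathsf e).
\]
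Hence $U+|\dot v'|\lesssim\mathsf e$, and therefore $\mathsf m\lesssim w$. After summation over $n_1$, the normalized measure is $O(\mathsf f)$.

\emph{Step 3: one tube.} Let $E_\nu\subseteq E$ have measure $L_\nu$, and let $I_\nu$ be the measure of the $\nu$-edges in $E_\nu^2$. Count pairs of edges with a common endpoint $t'$. The Cauchy--Schwarz inequality and Steps 1 and 2 give
\[
I_\nu^2\lesssim L_\nu\big(I_\nu(\mathsf f+1/N)+L_\nu^2\mathsf f\big).
\]
Together with $I_\nu\le L_\nu^2$, this yields
\begin{equation}\label{eq:OneTube}
I_\nu\lesssim L_\nu^{3/2}\mathsf f^{1/2}+L_\nu/N .
\end{equation}

\emph{Step 4: common neighbours of three points.} The \emph{direction} of an edge at $t$ is the unit covector $\mathsf n=\operatorname{sgn}(t-t')\,d_{x_*}\!\dist(x_*,x_*')$. For a $\nu$-edge it lies within $O(\omega)$ of $ds_{\Gamma_\nu}$. Fix three points. Consider their common neighbours, in any tubes, at which the three directions are $R\omega$-separated. Let $\mathsf m$ be the Lebesgue measure of their times.

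We may replace $\dist^2$ by a Taylor polynomial of bounded degree, with error $O(\lambda^{-100})$ in $C^1$. Then Lemma \ref{lem:Curve} and \eqref{eq:E4} give
\[
1-\mathsf n_i\cdot\frac{dx_*}{dt}=O(\omega^2\theta^2r\ell/\mathsf m),\qquad i=1,2,3 .
\]
The $\mathsf n_i$ are $R\omega$-separated points of an ellipse. So the matrix with rows $(1,-\mathsf n_i)$ has smallest singular value $\gtrsim(R\omega)^2$. It follows that $\mathsf m/(r\ell)\lesssim\theta^2R^{-2}\lesssim(NR)^{-2}$.

\emph{Step 5: summing the tubes.} Partition the directions at each point into arcs of length $\sim\min(R\omega,1)$. Call $t$ \emph{broad} if no arc contains a hundredth of the measure $\deg(t)$ of the edges $(t,\cdot)$. At a broad $t$, a fixed proportion of the triples of edges is separated as in Step 4. By H\"older's inequality,
\[
\int_{\text{broad}}\deg\le L^{2/3}\Big(\int_{\text{broad}}\deg^3\Big)^{1/3}\lesssim L^{5/3}(NR)^{-2/3}.
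\]
At every other $t$, keep only the edges in one heaviest arc. Repeat this selection in the remaining graph for the endpoint $t'$. Up to the broad terms, a fixed proportion of the edges survives. Each time is now an endpoint of surviving $\nu$-edges for only $O(R)$ tubes $\nu$. Let $E_\nu$ be the set of these endpoints. Then $\sum_\nu L_\nu\lesssim RL$, and summing \eqref{eq:OneTube} finishes the proof.
\end{proof}

\subsection{The $L^{9/4}L^\infty$ estimate}
Choose a point measurably for each $t\in[0,1]$, and restrict $\cK_N$ to these points. We claim that
\begin{equation}\label{eq:Restricted}
|\langle\cK_Nf_1,f_2\rangle|\lessapprox\lambda^{19/9}|E|^{10/9}\qquad\text{if }|f_1|,|f_2|\le1_E .
\end{equation}
Apply this to $E=\{t:\|\cT F(t)\|_{L^\infty(x_3>0)}>\beta\}$, with points at which $|\cT F|>\beta$. The $TT^*$ argument gives $\beta|E|^{4/9}\lessapprox\lambda^{19/18}\|F\|$. Only $O(\log\lambda)$ dyadic levels $\beta$ matter, so \eqref{eq:Restricted} completes the proof of Proposition \ref{prop:Gliding}.

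By \eqref{eq:Position} we may assume that $E$ lies in an interval of length $O(r\ell)$. Write
\[
|E|=r\ell L,\qquad\hbar_*=\hbar/r^3\le1,\qquad\alpha_*=\alpha/r,
\]
so that $(\lambda r\ell)^{-1}\sim(\omega r)^2\hbar_*$. Lemma \ref{lem:Local} with $(p,q)=(2+\epsilon,\infty)$ bounds the left side of \eqref{eq:Restricted} by $\lambda^{C\epsilon}N\lambda^2|E|$. This suffices if $L\ge N^9\hbar_*$. So assume
\begin{equation}\label{eq:SmallSet}
1/N\le(\hbar_*/L)^{1/9}.
\end{equation}

Suppose that $|K_\nu|\lessapprox r^2A$, and that the kernel is negligible outside a subset of $E^2$ of normalized measure $I$. Then the left side of \eqref{eq:Restricted} is $\lessapprox\lambda^3\omega^2r^2A(r\ell)^2I$. As $\omega r\lesssim1$, it is enough to show
\begin{equation}\label{eq:Goal}
\mathcal Q:=A\,I\,\hbar_*^{-8/9}L^{-10/9}\lesssim1 .
\end{equation}

\emph{Case I.} Here $A=\hbar_*/(N\alpha_*)$ and $\alpha_*\gtrsim\max(N^{-2},\hbar_*^{1/3})$. If $N\alpha_*\gtrsim\hbar_*^{1/9}$, then $I\le L^2$ suffices. Otherwise $\alpha\ll\theta$ and $N\le\hbar_*^{-2/9}$, whence $N\le N^{-3}\hbar_*^{-1}=\theta^3/\hbar$. Lemma \ref{lem:Incidence} applies with $\mathsf f\sim N^3\alpha_*^2$ and $R=1$, and its third term is dominated by the second or by $I\le L^2$. Therefore
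\[
\mathcal Q\lesssim\hbar_*^{1/9}\big(N^{-5/3}\alpha_*^{-1}+N^{1/2}\big)\lesssim1,
\]
because $\alpha_*\gtrsim N^{-5/3}\hbar_*^{1/18}$.

\emph{Case II.} Write $A=\hbar_*^{5/6}B$. By Lemma \ref{lem:Pointwise} and \eqref{eq:SmallSet}, we may take
\begin{equation}\label{eq:B}
B\le\hbar_*^{-1/12}N^{-1/2}\le\hbar_*^{-1/36}L^{-1/18}.
\end{equation}
If $L^{10}\le\hbar_*$, then $I\le L^2$ gives $\mathcal Q\le\hbar_*^{-1/12}L^{5/6}\le1$.

Otherwise \eqref{eq:SmallSet} gives $N\ge\hbar_*^{-1/10}$, so $B\le N^{1/3}$. Put $Y=\min(N,(M\alpha)^{-1})\gtrsim1$. By the last bound in Lemma \ref{lem:Pointwise}, we may also take $B\le Y^{1/3}$. We apply Lemma \ref{lem:Incidence} with $\mathsf f\sim(NY)^{-1}$ and eliminate $N$ by \eqref{eq:SmallSet}:
\[
\mathcal Q\lesssim B\hbar_*^{1/54}L^{13/27}R^{-2/3}+BRL^{1/3}Y^{-1/2}+BR\,\hbar_*^{1/18}L^{-2/9}.
\]
Choose $R=\max(1,B^{1/2}L^{2/3})$.
\begin{itemize}
\item By \eqref{eq:B}, the first term is at most $B^{1/3}L^{4/9}R^{-2/3}\le1$.
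\item The second term is $\lesssim\max(B,B^{3/2})Y^{-1/2}\lesssim1$.
\item By \eqref{eq:B}, the third term is at most $R(\hbar_*/L^{10})^{1/36}$, and $R\lesssim(L^{10}/\hbar_*)^{1/72}$.
\end{itemize}
This proves \eqref{eq:Goal}. Propositions \ref{prop:Gliding}, \ref{prop:Regular}, and \ref{prop:Scalar} follow, and with them Theorems \ref{thm:Main} and \ref{thm:Wave}. \hfill$\Box$

\section{Sharpness of the range}\label{section:Sharp}

The three-dimensional examples in \cite{I12,ILPa} are products of a planar wave and a Gaussian. Ours couples the variables. In a cylinder, the frequency of a gallery mode is concave in the mode number and convex in the axial frequency. We superpose modes along a direction in which the two curvatures cancel. Such null directions also produce the loss for non-elliptic Schr\"odinger equations on tori (cf.\ \cite{BD}).

\begin{proof}[Proof of Theorem \ref{thm:Sharp}]
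Use cylindrical coordinates $(r,\vartheta,y)$. Let $\Omega$ be smooth, bounded, and convex, and equal to $\{r<1\}$ in $\{|y|\le4\}$. We may take $T\le1$. If $\psi$ solves the Dirichlet wave equation in the cylinder, then
\[
\cE=\nabla\partial_y\psi-(\Delta\psi)e_y,\qquad\cH=\partial_t\nabla\times(\psi e_y)
\]
solves \eqref{eq:Maxwell} without charges or currents. Knapp's example for $\psi$ in the interior shows that $\frac1p+\frac1q\le\frac12$ is necessary.

Let $j_{n,k}$ be the $k$th positive zero of the Bessel function $J_n$. For $n\sim\lambda$ and $k\sim\lambda^{1/3}$, Olver's uniform expansions \cite[\S\S10.19--10.21]{DLMF} give
\[
j_{n,k}=nZ\Big(\frac{\pi(k-1/4)+O(1/k)}n\Big)+O(1/n),\qquad|J_n'(j_{n,k})|\sim\lambda^{-11/18}.
\]
Here $Z(b)=1+c_0b^{2/3}+\dots$ is analytic in $b^{2/3}$, and $c_0>0$. They also give $J_n(\varsigma)\sim\lambda^{-1/3}$, with positive sign, for $|\varsigma-n|\ll\lambda^{1/3}$.

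Let $b_0=\lambda^{-2/3}$ and $Z_i=Z^{(i)}(b_0)$. Then $Z_1\sim\lambda^{2/9}$, $-Z_2\sim\lambda^{8/9}$, and $Z'''=O(\lambda^{14/9})$ near $b_0$. Put
\[
\beta=(-Z_0Z_2)^{1/2}\sim\lambda^{4/9},\qquad d=\pi(k-\tfrac14)-b_0n .
\]
For a small constant $c>0$, define
\[
\psi=\sum_{\lambda\le n\le2\lambda}\ \sum_{k:\,|d|\le c\lambda^{1/9}}\int\chi\Big(\frac{\eta-\beta d}{c\lambda^{4/9}}\Big)J_n(j_{n,k}r)\,e^{i(n\vartheta+\eta y-t(j_{n,k}^2+\eta^2)^{1/2})}\,d\eta ,
\]
with $\chi\ge0$. The set of $(n,k,\eta)$ has measure $\sim\lambda^{14/9}$. By orthogonality, $\|\psi(t)\|_{L^2}\sim\lambda^{7/9-11/18}=\lambda^{1/6}$. Hence $\|(\cE,\cH)(0)\|_{\mathbb H^s}\lesssim\lambda^{2+s+1/6}$.

On this set, Taylor's formula gives
\[
j_{n,k}=nZ_0+Z_1d+\frac{Z_2d^2}{2n}+o(1),\qquad\frac{\eta^2}{2j_{n,k}}=-\frac{Z_2d^2}{2n}+O(c).
\]
The quadratic terms cancel. So for $t\in[0,1]$ and $|y|\le2/\beta$, the phase of $\psi$ equals
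\[
n(\vartheta-Z_0t)+d(\beta y-Z_1t)+O(c).
\]
For every $t$ choose $|y_t|\le1/\beta$ with $\beta y_t-Z_1t=2l$, $l\in\mathbb Z$, and put $\vartheta_t=Z_0t+2lb_0$. Consider the set
\[
|\vartheta-\vartheta_t|\le c\lambda^{-1},\qquad|y-y_t|\le\lambda^{-5/9},\qquad|r-1/Z_0|\le c\lambda^{-2/3}.
\]
It lies in the cylinder and has volume $\sim\lambda^{-20/9}$. On it, all phases equal $-\pi l/2+O(c)$ modulo $2\pi$, and $|j_{n,k}r-n|\lesssim c\lambda^{1/3}$. The component $\cE_y$ arises from $\psi$ by inserting the factor $j_{n,k}^2\sim\lambda^2$. Therefore
\[
\|\cE(t)\|_{L^q}\gtrsim\lambda^{2+\frac{14}9-\frac13-\frac{20}{9q}}\qquad\text{for all }t\in[0,1].
\]

By integration by parts in $\eta$, $\psi$ and its derivatives are negligible for $|y|\ge1$. Multiplying the data of $\psi$ by $\chi(y)$ thus changes the solution only negligibly. By finite speed of propagation, the result is a solution on $\Omega$ for $t\le1$. Applying \eqref{eq:Strichartz} to its real and imaginary parts forces
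\[
\frac{19}{18}-\frac{20}{9q}\le\frac32-\frac3q-\frac1p+\delta,\qquad\text{that is,}\qquad\frac9p+\frac7q\le4+9\delta . \qedhere
\]
\end{proof}

The function $\psi$ itself shows that Theorem \ref{thm:Wave} is sharp for Dirichlet conditions.

\end{document}
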